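\documentclass[11pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}

\newcommand{\Nn}{\mathbb{N}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Ee}{\mathop{\mathbb{E}}\nolimits}
\newcommand{\rk}{\mathop{\mathrm{rk}}\nolimits}
\newcommand{\ord}{\mathop{\mathrm{ord}}\nolimits}
\newcommand{\Hom}{\mathop{\mathrm{Hom}}\nolimits}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

{\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
}
{\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
}

\title[Waring's problem for integer polynomials]{Waring's problem for polynomials\linebreak\ with integer coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}


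\begin{document}

\begin{abstract}
We prove the Hardy--Littlewood asymptotic formula for the number of
representations $P=Q_1^k+\cdots+Q_s^k$ in $\Zz[x_1,\ldots,x_n]$, with $Q_i$ of
degree at most $d$ and of bounded height, as soon as
$s>(12k+4)(1^n+2^n+\cdots+k^n)$. This number of terms does not depend on $d$.
It is within a factor $O(1+k/n)$ of the number required by a counting argument
for large $d$, so it has the best possible order when $n\ge k$.
The formula extends to every finitely generated torsion-free ring, again with a
number of terms independent of the degree. The main tool is a mean value theorem
of Vinogradov type for these rings.
\end{abstract}

\maketitle


\section{Introduction}
\label{sec:intro}

Let $A$ be a commutative ring and let $k\ge2$ be an integer. Waring's problem for
$A$ concerns the equation
\begin{equation}
\label{eq:dag}
P=Q_1^k+\cdots+Q_s^k, \qquad Q_1,\ldots,Q_s\in A.
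\tag{\dag}
\end{equation}
In its strongest form, one requires the $Q_i^k$ to be about as small as $P$ and
one asks for the number of solutions.

\bigskip

This form of the problem is well studied for rings of dimension one. For $A=\Zz$
the asymptotic formula of Hardy and Littlewood is known with $O(k^2)$ terms
\cite{Wo1}, \cite{BDG}, \cite{Wo2}, and the existence of a solution with $O(k)$
terms \cite{CD}. Siegel \cite{Si} treated rings of algebraic integers, and Birch
\cite{Bi1} showed that the number of terms can be chosen independently of the
number field. For $\mathbb{F}_q[t]$ we refer to \cite{GaVa}, \cite{LiWo} for
existence and to \cite{Sa}, \cite{HL} for the asymptotic formula.

In higher dimension, Bodin and Car \cite{BC} used approximate roots to write a
polynomial $P\in F[x,y]$ of large degree, over a suitable field $F$, in the form
(\ref{eq:dag}) with $\deg Q_i^k\le\deg P+k^3$. Their number of terms grows like
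$\ln\deg P$, and they asked for one that does not depend on the degree.
Fr\"oberg, Ottaviani and Shapiro \cite{FOS} showed that $k^n$ terms suffice for a
general complex polynomial of degree $kd$ in $n$ variables. Sums of $k$th powers in
$\Zz[x]$, with no condition of size, were studied in \cite{CH}. These works
neither count the solutions nor control their coefficients.

\bigskip

Our aim is to obtain independence of the degree for the strongest form of the
problem over $\Zz[x_1,\ldots,x_n]$. Denote by $\|Q\|$ the \emph{height} of $Q$,
the largest absolute value of its coefficients. Let $\mathcal N(P,X)$ be the
number of solutions of (\ref{eq:dag}) with $\deg Q_i\le d$ and $\|Q_i\|\le X$.
Put
$$N=\binom{d+n}{n},\qquad M=\binom{kd+n}{n},\qquad R=\sum_{j=1}^k\binom{jd+n}{n}.$$
For $\deg P\le kd$, equation (\ref{eq:dag}) is a system of $M$ equations of
degree $k$ in $sN$ integers. We prove that
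\begin{equation}
\label{eq:main}
\mathcal N(P,X)=\mathfrak S(P)\,\mathfrak I(P/X^k)\,X^{sN-kM}+O(X^{sN-kM-\delta})
\end{equation}
for some $\delta>0$, uniformly in $P$, whenever
$$s>(12k+4)(1^n+2^n+\cdots+k^n).$$
Here $\mathfrak S$ is the product of the $p$-adic densities and $\mathfrak I$ is
the real density. The exponent $\delta$ and the implied constant depend on $d$;
it is the number of terms which is uniform.

The general theorems on systems of forms \cite{Bi2}, \cite{RM} cannot give such a
statement. They need every linear combination of the $M$ forms to involve a number
of variables that grows with $M$, while $Q_1(0)^k+\cdots+Q_s(0)^k$ involves only
$s$. The closest earlier work is the mean value theorem of Parsell, Prendiville and
Wooley \cite[Theorem 2.1]{PPW}. It leads to (\ref{eq:main}) for $s>2(k+1)R$,
a number which grows like $d^n$. Sharp mean values are known for $d=1$ \cite{GZ}
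and for the ring $\Zz[t]/(t^2)$ (see \cite{Wo3}), and for $k=2$ the sharp
decoupling exponents are reduced to linear algebra in \cite{GOZZ}.

In Section \ref{sec:powers} we bound the codimension of the powers of a space of
polynomials. In Section \ref{sec:vandermonde} we deduce that certain block
Vandermonde matrices seldom lose much rank. Section \ref{sec:mean} turns this fact
into a mean value theorem. It follows Wooley's efficient congruencing \cite{Wo1},
\cite{PPW}, with one essential change: we keep the singular solutions of the
congruences, and we show that what they cost is paid for by their scarcity.
Formula (\ref{eq:main}) is Theorem \ref{th:sum} of Section \ref{sec:strict}.

\bigskip

The proof applies to any finitely generated ring $A$ without additive torsion,
the degree being taken with respect to a fixed set of generators. The following
table lists values of $s$ for which (\ref{eq:main}) holds. In it $\mathcal O$ is the
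ring of integers of any number field, and $n=\dim A\otimes\Cc$.

\renewcommand{\arraystretch}{1.4}
\begin{center}
\begin{tabular}{|c|c|c|c|}
\cline{2-4} \multicolumn{1}{c|}{} & $A$ & $d$ & $s$ \\
\hline Proposition \ref{prop:poly} & $\mathcal O[x_1,\ldots,x_n]$ & any & $(12k+4)\sum_{j\le k}j^n+1$ \\
\hline Proposition \ref{prop:fg} & arbitrary & any & $O_A(k^{n+2})$ \\
\hline Proposition \ref{prop:smooth} & smooth closure & large & $(12k+4)(1+\sum_{j\le k}j^{n+1})+1$ \\
\hline
\end{tabular}
\end{center}

\medskip

For odd $k$ we deduce that every $P\in k!\,\Zz[x_1,\ldots,x_n]$ of large degree is a
sum of $O_n(k^{n+2})$ $k$th powers with $\deg Q_i^k<\deg P+k$ and with heights of
the least possible order $\|P\|^{1/k}$ (Corollary \ref{cor:strict}). For every $k$
we deduce a passage from real to rational representations
(Corollary~\ref{cor:rational}).

There are $O(X^{sN})$ sums of $s$ powers with $\|Q_i\|\le X$. They can represent a
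positive proportion of the polynomials of height at most $X^k$ only if
$s\ge kM/N$, and $kM/N$ tends to $k^{n+1}$ with $d$. On the other hand
$1^n+\cdots+k^n\le k^n(1+\frac{k}{n+1})$. So our number of terms exceeds this
counting bound by a factor $O(1+k/n)$, and by a factor at most $29$ when
$n\ge k-1$.

As an example, take polynomials $P(x,y)$ of degree $300$ and sums of cubes, so that
$n=2$, $k=3$ and $d=100$.
\renewcommand{\arraystretch}{1.2}
\begin{center}
\begin{tabular}{|c|c|}
\cline{2-2} \multicolumn{1}{c|}{} & $s$ \\
\hline From \cite{Bi2} & more than $10^{10}$ \\
\hline From \cite{PPW} & $567225$ \\
\hline Theorem \ref{th:sum} & $561$ \\
\hline Counting bound & $27$ \\
\hline
\end{tabular}
\end{center}


\section{Powers of subspaces}
\label{sec:powers}

From now on $A$ is a non-zero commutative ring whose additive group is
torsion-free. A \emph{lattice} is a finitely generated additive subgroup
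$\Lambda\subset A$ containing~$1$. We write $\Lambda^j$ for the group generated by
the products of $j$ elements of $\Lambda$. We put $V=\Lambda\otimes\Cc\subset A\otimes\Cc$,
and for a subspace $H\subset V$ we write $H^j$ for the span of the products of $j$
elements of $H$. By polarization, $H^j$ is also spanned by the $h^j$ with $h\in H$.
In agreement with the introduction we set
$$N=\rk\Lambda,\qquad M=\rk\Lambda^k,\qquad R=\sum_{j=1}^k\rk\Lambda^j,\qquad
K=\sum_{j=1}^kj\rk\Lambda^j.$$
A positive integer $r$ is called \emph{admissible} for $\Lambda$ if every subspace
$H\subset V$ satisfies
\begin{equation}
\label{eq:adm}
\sum_{j=1}^k\dim(V^j/H^j)\le r\dim(V/H).
\end{equation}
This is the only property of $\Lambda$ on which our number of terms will depend.

\subsection{Polynomial rings}

Let $S_d$ be the space of complex polynomials of degree at most $d$ in
$x_1,\ldots,x_n$. We identify it with the space of forms of degree $d$ in
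$x_0,\ldots,x_n$.

\begin{lemma}
\label{lem:powers}
Let $j\ge1$, and let $H\subset S_d$ and $H'\subset S_{d'}$ be subspaces of
codimension at most $\rho$.
\begin{enumerate}
\item The codimension of $H^j$ in $S_{jd}$ is at most $j^n\rho$.
\item If $d/2\le d'\le d$, the codimension of $H'H^{j-1}$ in $S_{d'+(j-1)d}$ is at
most $2(2j)^n\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
We degenerate to monomials, as in the theory of generic initial ideals. The
invertible substitutions $x_0\mapsto\lambda_0x_0+\sum_{i\ge1}a_ix_i$,
$x_i\mapsto\lambda_ix_i$ $(i\ge1)$ form a connected solvable group. Consider the
pairs $(H_1,H_1')$, of the same dimensions as $(H,H')$, such that
$\dim H_1^j\le\dim H^j$ and $\dim H_1'H_1^{j-1}\le\dim H'H^{j-1}$. They form a
non-empty closed invariant subset of a product of Grassmannians. By Borel's fixed
point theorem we may therefore assume that $H$ and $H'$ are invariant. Then they are
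spanned by monomials and are stable under the operators $x_i\,\partial/\partial x_0$.
In affine terms: if $x^u\in H$, then $H$ contains all the multiples of $x^u$ of
degree at most $d$, and similarly for $H'$.

Let $x^w$ be a monomial of degree at most $jd$ and let $u=\lfloor w/j\rfloor$,
coordinate by coordinate. Distributing the factors of $x^{w-ju}$, we write $x^w$ as a
product of $j$ multiples of $x^u$, each of degree at most $d$. Thus $x^w\in H^j$
unless $x^u\notin H$. Each $u$ comes from at most $j^n$ exponents $w$, which
proves (1).

For (2) take $u=\lfloor w/2j\rfloor$, so that $\deg x^u\le d/2\le d'$. In the same way
a monomial $x^w\in S_{d'+(j-1)d}$ lies in $H'H^{j-1}$ unless $x^u\notin H$ or
$x^u\notin H'$.
\end{proof}

\begin{proposition}
\label{prop:poly}
Let $\mathcal O$ be the ring of integers of a number field, and let $\Lambda$ be the
lattice of polynomials of degree at most $d$ in $\mathcal O[x_1,\ldots,x_n]$. Then
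$r=1^n+2^n+\cdots+k^n$ is admissible.
\end{proposition}

\begin{proof}
For $\mathcal O=\Zz$ this is Lemma \ref{lem:powers}(1). In general
$V=S_d\times\cdots\times S_d$, with multiplication factor by factor. The fixed point
argument above, applied to the torus that rescales the factors, reduces us to
$H=H_1\times\cdots\times H_g$. Then $H^j=H_1^j\times\cdots\times H_g^j$, and we apply
the lemma to each factor.
\end{proof}

\subsection{Finitely generated rings}

Suppose that $A=\Zz[a_1,\ldots,a_g]$ and that $A\otimes\Cc$ has Krull dimension $n$.
Let $\Lambda_d$ be the lattice generated by the monomials of degree at most $d$ in the
$a_i$, and $V_d=\Lambda_d\otimes\Cc$. Note that $\Lambda_d^j=\Lambda_{jd}$.

\begin{proposition}
\label{prop:fg}
There is an integer $c$, depending only on $A$ and its generators, such that
$r=ck^{n+1}$ is admissible for $\Lambda_d$ for all $d\ge1$ and $k\ge2$.
\end{proposition}

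\begin{proof}
The graded algebra $\bigoplus_dV_d$ is generated in degree one and has dimension
$n+1$. By Noether normalization it is a finite module over a polynomial subring
$\bigoplus_dS_d$ in $n+1$ elements of degree one. Let $b_1,\ldots,b_m$ be homogeneous
generators of this module, of degrees $e_1,\ldots,e_m$. Let $H\subset V_d$ have
codimension $\rho\ge1$.

If $d<2\max e_i$, it is enough to note that $\dim V_{jd}=O(j^n)$. Otherwise, the
subspaces $H_0=H\cap S_d$ and $H_i=\{h\in S_{d-e_i}\mid b_ih\in H\}$ have codimension at
most $\rho$ in $S_d$ and $S_{d-e_i}$. We have $V_{jd}=\sum_ib_iS_{jd-e_i}$ and
$H^j\supset\sum_ib_iH_iH_0^{j-1}$. By Lemma \ref{lem:powers}(2),
$\dim(V_{jd}/H^j)\le2m(2j)^n\rho$.
\end{proof}

\subsection{Smooth varieties}

For a smooth variety the constant can be made absolute, at the price of a
factor $k$. The rest of the paper does not depend on this subsection.

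\begin{proposition}
\label{prop:smooth}
Suppose that the closure $Y$ of $\mathrm{Spec}(A\otimes\Cc)$ in $\mathbb P^g$ is smooth
of pure dimension $n$. Then $r=1+\sum_{j\le k}j^{n+1}$ is admissible for $\Lambda_d$ for
all sufficiently large $d$.
\end{proposition}

\begin{proof}
For large $d$ we have $V_d=H^0(Y,\mathcal O_Y(d))$. Give these spaces the $L^2$ norms
defined by the Fubini--Study metric and the volume form $\omega^n/n!$, where $\omega$ is
the Chern form. We use two known facts on each component of $Y$.
\begin{itemize}
\item If $(e_a)$ is an orthonormal basis of $V_d$, then $\sum_a|e_a|^2=(1+o(1))d^n$
uniformly on $Y$ (the theorem of Tian and Bouche, see \cite{Ze}).
\item As $a,b\to\infty$, the quotient norm on $V_{a+b}$ defined by the multiplication
$V_a\otimes V_b\to V_{a+b}$ is $(1+o(1))(\frac{a+b}{ab})^{n/2}$ times the $L^2$ norm,
uniformly on $V_{a+b}$ (Finski \cite[Theorem 1.1]{Fi}).
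\end{itemize}
Let $\mu:V_d^{\otimes j}\to V_{jd}$ be the multiplication. The second fact, used $j-1$
times, shows that all the eigenvalues of $\mu\mu^*$ are $(1+o(1))j^{-n}d^{n(j-1)}$.

Let $H\subset V_d$ have codimension $\rho$. Choose $(e_a)$ with all but $\rho$ of its
elements in $H$, and let $\pi$ be the orthogonal projection onto $(H^j)^\perp$. Then
\begin{align*}
(1+o(1))j^{-n}d^{n(j-1)}\dim(V_{jd}/H^j)&=\mathrm{tr}(\pi\mu\mu^*)
=\sum_{a_1,\ldots,a_j}\|\pi(e_{a_1}\cdots e_{a_j})\|^2\\
&\le j\sum_{e_a\notin H}\int_Y|e_a|^2\Big(\sum_b|e_b|^2\Big)^{j-1}.
\end{align*}
The last expression is $(1+o(1))j\rho\,d^{n(j-1)}$. Hence
$\dim(V_{jd}/H^j)\le(1+o(1))j^{n+1}\rho$, uniformly in $H$.
\end{proof}

\medskip

\emph{In what follows, $\Lambda$ is any lattice and $r$ is admissible for it. Implied
constants may depend on $\Lambda$, $k$, $r$, on the number of terms and on $\eps>0$.}


\section{Vandermonde matrices}
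\label{sec:vandermonde}

Let $W=\Lambda\oplus\Lambda^2\oplus\cdots\oplus\Lambda^k$, a free group of rank $R$, and
let $\Phi(f)=(f,f^2,\ldots,f^k)$. The differential of $\Phi(f_1)+\cdots+\Phi(f_r)$ at
$\mathbf f=(f_1,\ldots,f_r)$ is
$$D(\mathbf f)=\begin{pmatrix}
1&1&\cdots&1\\
2f_1&2f_2&\cdots&2f_r\\
\vdots&&&\vdots\\
kf_1^{k-1}&kf_2^{k-1}&\cdots&kf_r^{k-1}
\end{pmatrix}:\Lambda^r\longrightarrow W,$$
where the source is the product of $r$ copies of $\Lambda$, and each entry stands for a
multiplication map. In bases it is a matrix with $R$ rows and $rN$ columns, whose
entries are integer polynomials in the coordinates of $\mathbf f$. So it makes sense over
any field. Its \emph{corank} is $R$ minus its rank. To avoid any confusion with products
of lattices, we write $E^{\times r}$ from now on for a set of $r$-tuples.

\subsection{Complex coefficients}

\begin{proposition}
\label{prop:dim}
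The algebraic set
$$Z=\{(\phi,\mathbf f)\in(W\otimes\Cc)^*\times V^{\times r}\mid\phi\circ D(\mathbf f)=0\}$$
has dimension at most $rN$.
\end{proposition}

\begin{proof}
The argument is of the same kind as Terracini's lemma and the biduality theorem. For a
linear form $\phi$ put $P_\phi=\phi\circ\Phi$, a polynomial function on $V$. The fiber of
$Z$ over $\phi$ is $\Gamma_\phi^{\times r}$, where $\Gamma_\phi$ is the set of critical
points of $P_\phi$. All algebraic sets are given their reduced structure.

Let $Z_0$ be an irreducible component of $Z$ and let $Y$ be the closure of its projection
to $(W\otimes\Cc)^*$. By generic smoothness there is a smooth dense open subset $Z_1$ of
$Z_0$, open in $Z$, which maps submersively to the smooth locus of $Y$. Fix
$(\phi,\mathbf f)\in Z_1$ and write $\Gamma=\Gamma_\phi$. Then $\Gamma^{\times r}$ is smooth
at $\mathbf f$, so $\Gamma$ is smooth at each $f_i$. Let $\rho$ be the least of its
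codimensions at these points; say that it is attained at $f_1$. We have
$$\dim Z_0\le\dim Y+r(N-\rho),$$
and it remains to show that $\dim Y\le r\rho$.

Let $\psi$ be tangent to $Y$ at $\phi$, and let $f\in\Gamma$ be close to $f_1$. The point
$(\phi,f,f_2,\ldots,f_r)$ lies in $Z_1$, so $\psi$ lifts to a tangent vector
$(\psi,h,\ldots)$ at this point. Differentiating the equation $dP_\phi(f)=0$ gives
$$dP_\psi(f)+d^2P_\phi(f)(h,\cdot)=0.$$
As $dP_\phi$ vanishes on $\Gamma$, the tangent space $T_f\Gamma$ is in the kernel of the
symmetric form $d^2P_\phi(f)$. Hence $dP_\psi(f)$ vanishes on $T_f\Gamma$. This shows that
$P_\psi$ is constant on $\Gamma$ near $f_1$.

By the binomial formula, $P_\psi(f_1+y)-P_\psi(f_1)=\sum_{j=1}^k\psi_j(y^j)$ with
$\psi_j\in(V^j)^*$, and the linear map $\psi\mapsto(\psi_1,\ldots,\psi_k)$ is
unitriangular. Put $H=T_{f_1}\Gamma$. Suppose that $\psi_1=\cdots=\psi_{j-1}=0$. Taking
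the term of order $j$ along an arc of $\Gamma$ with tangent vector $h\in H$, we get
$\psi_j(h^j)=0$. So $\psi_j$ vanishes on $H^j$. Thus $T_\phi Y$ has a filtration whose
$j$th quotient embeds in $(V^j/H^j)^*$, and (\ref{eq:adm}) gives $\dim Y\le r\rho$.
\end{proof}

\begin{corollary}
\label{cor:rank}
\begin{enumerate}
\item There exist $f_1,\ldots,f_r\in\Lambda$ such that
$f_1^{k-1}V+\cdots+f_r^{k-1}V=V^k$.
\item There is a constant $C_0$ such that, for all large primes $p$ and all $\ell\ge0$, the
proportion of $\mathbf z\in(\Lambda/p\Lambda)^{\times r}$ for which $D(\mathbf z)$ has
corank at least $\ell$ is at most $C_0p^{-\ell}$.
\end{enumerate}
\end{corollary}

\begin{proof}
By the proposition the general corank is zero. As $\Lambda$ is Zariski dense in $V$, this
gives (1). The equations of $Z$ have integer coefficients. For large $p$ their reduction
defines a set of dimension at most $rN$ and of bounded degree, which has at most
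$C_0p^{rN}$ points over $\mathbb F_p$. A tuple $\mathbf z$ of corank $\ell$ accounts for
$p^\ell$ of these points.
\end{proof}

\subsection{Congruences}

\begin{lemma}
\label{lem:hensel}
Let $\mathbf z\in(\Lambda/p\Lambda)^{\times r}$ be such that $D(\mathbf z)$ has corank at
most $\ell$. Let $L$ be a subgroup of $W$ containing $p^cW$, where $c\ge1$. Choose
$\mathbf y\in(\Lambda\otimes\Zz_p)^{\times r}$ uniformly among the lifts of $\mathbf z$.
Then $\Phi(y_1)+\cdots+\Phi(y_r)$ lies in any given class modulo $L$ with probability at most
$p^{R+\ell c}/[W:L]$.
\end{lemma}

\begin{proof}
We may suppose that the corank is $\ell$. Select $R-\ell$ rows and $R-\ell$ columns of
$D(\mathbf z)$ forming an invertible matrix, and fix the coordinates of $\mathbf y$ that
correspond to the other columns. By Hensel's lemma, the values modulo $p^c$ of the selected
coordinates of $\sum\Phi(y_i)$ determine the selected coordinates of $\mathbf y$ modulo
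$p^c$. So each class modulo $p^cW$ has probability at most $p^{-(R-\ell)(c-1)}$. A class
modulo $L$ is the union of $p^{Rc}/[W:L]$ of them.
\end{proof}


\section{Mean values}
\label{sec:mean}

We fix a basis of each $\Lambda^j$, and we denote by $\|\cdot\|$ the largest absolute value
of a coordinate. As usual $e(z)=\exp(2\pi iz)$.

\begin{theorem}
\label{th:mean}
Let $t\ge(6k+2)r$ be an integer. The number of solutions of
\begin{equation}
\label{eq:sys}
f_1^j+\cdots+f_t^j=g_1^j+\cdots+g_t^j\qquad(1\le j\le k)
\tag{$\mathcal S$}
\end{equation}
with $f_i,g_i\in\Lambda$ and $\|f_i\|,\|g_i\|\le X$ is $O(X^{2tN-K+\eps})$.
\end{theorem}

\begin{remark*}
Because of the diagonal solutions, such a bound requires $t\ge K/N$. For polynomials in
$n$ variables $K/N$ tends with $d$ to $\sum_{j\le k}j^{n+1}\ge\frac{k+1}2\sum_{j\le k}j^n$.
So, among bounds independent of $d$, the one given by Proposition \ref{prop:poly} is
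optimal up to a factor $12$.
\end{remark*}

Here is the idea of the proof. When most variables lie in one class modulo $p^b$, the system
imposes strong congruences on the remaining ones. We let $r$ polynomials bear all these
congruences. If their Vandermonde matrix has corank $\ell$, we lose a factor $p^{k\ell b}$.
But we are free to choose these polynomials at any one of $B$ consecutive $p$-adic digits,
with $B$ comparable to $b$. If corank $\ell$ cannot be avoided at any of these digits, then
by Corollary \ref{cor:rank} each group of $2r$ variables gains nearly $p^{-\ell B}$. So
$O(k)$ groups pay for the loss.

\medskip

\textbf{Notation.}
Put $v=6k+1$ and $\kappa=\frac{4k}{4k+1}$. By orthogonality and a trivial estimate, it is
enough to treat $t=(v+1)r$. Fix a prime $p$ to which Corollary \ref{cor:rank} applies and
such that $p^{1-\kappa}\ge4C_0$. Let $\mathcal B_m\subset\Lambda$ be the set of elements
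with coordinates in $[0,p^m)$.

Let $m$ be given. For $0\le a\le m$, a \emph{class of level $a$} is a set
$\xi=f_\xi+p^a\mathcal B_{m-a}$ with $f_\xi\in\mathcal B_a$. If $a<m$ it is the union of
$p^N$ classes of level $a+1$, its \emph{children}; they are indexed by the next digit
$z\in\mathcal B_1$. The corank of an $r$-tuple of children, with digits $\mathbf z$, is the
corank of $D(\mathbf z)$ modulo $p$.

Integrals are taken over the torus $\Hom(W,\Rr/\Zz)$, of total mass one, and $\Ee$ denotes
an average. For $\xi$ of level $a$, $a\le b\le m$ and $0\le\ell\le R$ we set
$$F_\xi(\alpha)=\Ee_{f\in\xi}e\big(\alpha(\Phi(f))\big),\qquad G_\xi=|F_\xi|^{2r},\qquad
G_\xi^{(b)}=\Ee_{\omega}G_\omega,$$
$$\Pi_{\xi,\ell}=\Ee_{\zeta_1,\ldots,\zeta_r}\mathbf 1_{\text{corank}\le\ell}\,
|F_{\zeta_1}\cdots F_{\zeta_r}|^2\qquad(a<m).$$
Here $\omega$ runs over the classes of level $b$ contained in $\xi$, and each $\zeta_i$ runs
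over the children of $\xi$. By convexity,
\begin{equation}
\label{eq:convex}
G_\xi\le G_\xi^{(b)},\qquad G_\xi\le\Pi_{\xi,R},\qquad
\Pi_{\xi,\ell}\le\Pi_{\xi,R}\le G_\xi^{(a+1)}.
\end{equation}

The binomial formula gives
\begin{equation}
\label{eq:translate}
\Phi(f_\xi+p^ay)=\Phi(f_\xi)+T_\xi\Phi(y),
\end{equation}
where $T_\xi:W\to W$ multiplies $\Lambda^j$ by $p^{ja}$ and then applies a unitriangular
automorphism. The group $L_\xi=T_\xi W$ has index $p^{Ka}$ and contains $p^{ka}W$. We say
that a function on the torus is \emph{$\xi$-periodic} if it is invariant under translation
by the annihilator of $L_\xi$. Since $\Phi(\xi)$ lies in a single class modulo $L_\xi$, the
function $|F_\omega|$ is $\xi$-periodic for every class $\omega\subset\xi$.

Finally let $\mathcal J_m=p^{Km}\int G_{\mathcal B_m}^{v+1}$. The number of solutions of
(\ref{eq:sys}) in $\mathcal B_m$ is $p^{(2tN-K)m}\mathcal J_m$. The system is invariant under
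translation, so we have to prove that $\mathcal J_m\ll p^{\eps m}$. By (\ref{eq:translate}),
every class $\xi$ of level $a$ satisfies
\begin{equation}
\label{eq:scale}
\int G_\xi^{v+1}=p^{-K(m-a)}\mathcal J_{m-a}.
\end{equation}

\medskip

\textbf{First step: one digit.}
Fix $\alpha$ and a class $\xi$ of level $a<m$. Let $\ell(\xi)$ be the least $\ell\ge0$ such
that $G_\xi\le4\Pi_{\xi,\ell}$ at $\alpha$. By (\ref{eq:convex}) it exists and is at most $R$.
We claim that
\begin{equation}
\label{eq:digit}
G_\xi\le p^{-\kappa\ell(\xi)}G_\xi^{(a+1)}.
\end{equation}
This is clear if $\ell=\ell(\xi)$ is zero. Otherwise write
$F_\xi^r=\Ee F_{\zeta_1}\cdots F_{\zeta_r}$ and separate the tuples of corank less than
$\ell$ from the others. The Cauchy--Schwarz inequality and Corollary \ref{cor:rank} give
$$G_\xi\le2\Pi_{\xi,\ell-1}+2C_0p^{-\ell}\Pi_{\xi,R}.$$
The first term is less than $G_\xi/2$ by the minimality of $\ell$. Hence
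$G_\xi\le4C_0p^{-\ell}G_\xi^{(a+1)}$, and (\ref{eq:digit}) follows from the choice of $p$.

\medskip

\textbf{Second step: the best digit.}
Let $B\ge1$ with $2B\le m$. For a class $\xi$ whose level lies in $[B,2B)$, define the
$\xi$-periodic function
$$U_{\xi,\ell}=\min\big(G_\xi,\ 4\Pi_{\xi,\ell},\ p^{-\kappa\ell B}G_\xi^{(2B)}\big).$$
We claim that every class $\eta$ of level $B$ satisfies
\begin{equation}
\label{eq:best}
G_\eta\le\sum_{b=B}^{2B-1}\ \sum_{\ell=0}^R\ \Ee_{\xi\subset\eta,\ \xi\text{ of level }b}
U_{\xi,\ell}.
\end{equation}

Fix $\alpha$. For $\xi$ of level $a<2B$ put $w_\xi=G_\xi/G_\xi^{(a+1)}$; if the denominator
vanishes then so does $G_\xi$, and we put $w_\xi=0$. By (\ref{eq:digit}),
$w_\xi\le p^{-\kappa\ell(\xi)}\le1$. For $\xi\subset\eta$ of level at most $2B$ put
$$\mu_\xi=G_\xi\prod_{\xi\subsetneq\zeta\subset\eta}w_\zeta,$$
the product being over classes $\zeta$. Below level $2B$, each $\mu_\xi$ is the average of
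$\mu$ over the children of $\xi$. So it is also the average of $\mu_\omega$ over the classes
$\omega\subset\xi$ of level $2B$. In particular this holds for $\mu_\eta=G_\eta$.

A class $\omega\subset\eta$ of level $2B$ is contained in one class $\zeta$ of each level
$B,\ldots,2B-1$. We give it the label $(b,\ell)$, where $\ell$ is the least of the $B$ numbers
$\ell(\zeta)$ and $b$ is the first level at which it occurs. For $\xi\subset\eta$ of level $b$
let
$$\nu_{\xi,\ell}=\Ee_{\omega\subset\xi}\ \mu_\omega\,\mathbf 1_{\omega\text{ has label }(b,\ell)}.$$
Then $G_\eta=\sum_b\sum_\ell\Ee_\xi\nu_{\xi,\ell}$, and it suffices to check that
$\nu_{\xi,\ell}\le U_{\xi,\ell}$. First, $\nu_{\xi,\ell}\le\mu_\xi\le G_\xi$. Second,
$\nu_{\xi,\ell}=0$ unless $\ell(\xi)=\ell$, and in that case $G_\xi\le4\Pi_{\xi,\ell}$.
Third, a class $\omega$ with label $(b,\ell)$ has $\mu_\omega\le p^{-\kappa\ell B}G_\omega$.
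This proves (\ref{eq:best}).

\medskip

\textbf{Third step: the congruences.}
Let $\xi$ and $\xi'$ be any classes, of levels $a<b$, and let $kb\le c\le m$. Let $U\ge0$ be
continuous and $\xi'$-periodic. We claim that
\begin{equation}
\label{eq:congr}
\int\Pi_{\xi,\ell}\,U\le p^{R+k\ell b-K(b-a)}\max_{\omega\text{ of level }c}\int G_\omega U.
\end{equation}

Denote the maximum by $\Omega$. Fix children $\zeta_1,\ldots,\zeta_r$ of $\xi$, of corank at
most $\ell$. Choose classes $\omega_i\subset\zeta_i$ of level $c$, uniformly and
independently. As $p^cW\subset L_{\xi'}$, the class of $\Phi(f_1)+\cdots+\Phi(f_r)$ in
$W/L_{\xi'}$ is the same for all $f_i\in\omega_i$. Let $\pi_w$ be the probability that this
class is $w$, and let
$$\Theta_w=\Ee\ \mathbf 1_{\text{the class is }w}\,F_{\omega_1}\cdots F_{\omega_r},
\qquad\text{so that}\qquad F_{\zeta_1}\cdots F_{\zeta_r}=\sum_w\Theta_w.$$
Under translation by the annihilator of $L_{\xi'}$, the $\Theta_w$ transform by distinct
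characters. So they are orthogonal for the measure $U\,d\alpha$. By H\"older's inequality
$\int|F_{\omega_1}\cdots F_{\omega_r}|^2U\le\Omega$, and the triangle inequality then gives
$\int|\Theta_w|^2U\le\pi_w^2\Omega$. Therefore
$$\int|F_{\zeta_1}\cdots F_{\zeta_r}|^2\,U\le\Omega\max_w\pi_w.$$

To bound $\pi_w$, write $f_i=f_\xi+p^ay_i$. By (\ref{eq:translate}), prescribing $w$ confines
$\sum\Phi(y_i)$ to at most one class modulo $L=\{y\in W\mid T_\xi y\in L_{\xi'}\}$. This group
contains $p^{kb}W$, and
$$[W:L]=[L_\xi:L_\xi\cap L_{\xi'}]\ge[W:L_{\xi'}]/[W:L_\xi]=p^{K(b-a)}.$$
Lemma \ref{lem:hensel} gives $\pi_w\le p^{R+k\ell b-K(b-a)}$. Averaging over the $\zeta_i$, we
obtain (\ref{eq:congr}).

\medskip

\textbf{The recursion.}
For $1\le B\le m$ define
$$\mathcal I(B)=\max\ p^{K(m-a)-2k\ell B}\int\Pi_{\xi,\ell}\,G_\eta^v,$$
the maximum being over $0\le\ell\le R$, over the classes $\xi$ of any level $a<B$ and over the
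classes $\eta$ of level $B$. We show that if $2kB\le m$, then
\begin{equation}
\label{eq:rec}
\mathcal I(B)\ll B^v\ \mathcal I(2kB)^{\theta_1}\ \mathcal I(2B)^{\theta_2}
\max_{B\le b<2B}\mathcal J_{m-b}^{\theta_3},
\end{equation}
with a constant independent of $B$ and $m$, where
$$\theta_1=\frac1v,\qquad\theta_2=\frac12-\frac kv,\qquad\theta_3=1-\theta_1-\theta_2\ge\frac12.$$
These exponents are positive and satisfy
\begin{equation}
\label{eq:theta}
2k\theta_1+2\theta_2=1,\qquad\kappa v\theta_2=2k,\qquad
(\theta_1+\theta_2)+v\theta_2+(v+1)\theta_3=v.
\end{equation}

Take $\xi,\ell,\eta$ attaining the maximum. By (\ref{eq:best}) and convexity, there are a class
$\xi'$ of some level $b\in[B,2B)$ and an integer $\ell'$ such that
$$\int\Pi_{\xi,\ell}\,G_\eta^v\le((R+1)B)^v\int\Pi_{\xi,\ell}\,U_{\xi',\ell'}^v.$$
Apply (\ref{eq:congr}) with $c=2kB$. As $k\ell b\le2k\ell B$, we find a class $\omega$ of level
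$2kB$ such that
$$\mathcal I(B)\ll B^vp^{K(m-b)}\int G_\omega\,U_{\xi',\ell'}^v.$$
We split the exponent $v$ according to the last relation of (\ref{eq:theta}) and use the three
upper bounds that define $U_{\xi',\ell'}$. Writing $\Pi'=\Pi_{\xi',\ell'}$, we get
$$G_\omega\,U_{\xi',\ell'}^v\le4p^{-2k\ell'B}\,\big(\Pi'G_\omega^v\big)^{\theta_1}
\big(\Pi'(G_{\xi'}^{(2B)})^v\big)^{\theta_2}\big(G_{\xi'}^{v+1}\big)^{\theta_3}.$$
By the definition of $\mathcal I$, convexity and (\ref{eq:scale}), the integrals of the three
expressions in parentheses are at most $p^{-K(m-b)}$ times, respectively,
$$p^{4k^2\ell'B}\,\mathcal I(2kB),\qquad p^{4k\ell'B}\,\mathcal I(2B),\qquad\mathcal J_{m-b}.$$
We apply H\"older's inequality. Since $4k^2\theta_1+4k\theta_2=2k$, the powers of $p^{\ell'B}$
cancel, and we obtain (\ref{eq:rec}).

\medskip

\textbf{End of the proof.}
Suppose that $p^{-\delta m}\mathcal J_m$ is unbounded for some $\delta>0$. This sequence then
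exceeds all its previous terms infinitely often. So there are arbitrarily large $m$ such that
$$\mathcal J_{m-b}\le p^{-\delta b}\mathcal J_m\qquad(0\le b\le m).$$
Fix such an $m$, and define $\lambda(B)$ by $\mathcal I(B)=p^{\lambda(B)B}\mathcal J_m$.

Taking $\xi=\mathcal B_m$ and $\ell=R$, we see from (\ref{eq:convex}) that
$\mathcal J_m\le p^{2kRB}\mathcal I(B)$. On the other hand (\ref{eq:convex}), H\"older's
inequality and (\ref{eq:scale}) show that each integral in the definition of $\mathcal I(B)$ is at
most $p^{-K(m-B)}\mathcal J_m$. Thus
\begin{equation}
\label{eq:range}
-2kR\le\lambda(B)\le K\qquad(1\le B\le m).
\end{equation}
Now (\ref{eq:rec}) gives
$$\lambda(B)\le2k\theta_1\lambda(2kB)+2\theta_2\lambda(2B)-\frac\delta2+O\Big(\frac{\ln2B}{B}\Big).$$
Recall that $2k\theta_1+2\theta_2=1$. Hence there is a $B_0$, independent of $m$, such that
$$\max\big(\lambda(2B),\lambda(2kB)\big)\ge\lambda(B)+\frac\delta4\qquad(B_0\le B\le m/2k).$$
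Choose an integer $i$ with $i\delta/4>K+2kR$, and then $m\ge(2k)^iB_0$. Applying the last
inequality $i$ times, starting from $B_0$, we contradict (\ref{eq:range}). Theorem
\ref{th:mean} is proved.\hfill\qedsymbol


\section{Sums of $k$th powers of small height}
\label{sec:strict}

For $P\in\Lambda^k$ let $\mathcal N(P,X)$ be the number of solutions of (\ref{eq:dag}) with
$Q_i\in\Lambda$ and $\|Q_i\|\le X$. We identify $\Lambda\otimes\Rr$ with $\Rr^N$, and
$\Lambda^k\otimes\Rr$ and its dual with $\Rr^M$. For $\gamma\in(\Qq/\Zz)^M$ of order $q$ and
$\beta\in\Rr^M$ put
$$S_\gamma=\Ee_{f\in\Lambda/q\Lambda}e(\gamma\cdot f^k),\qquad
I(\beta)=\int_{[-1,1]^N}e(\beta\cdot f^k)\,df,$$
$$\mathfrak S(P)=\sum_\gamma S_\gamma^s\,e(-\gamma\cdot P),\qquad
\mathfrak I(y)=\int_{\Rr^M}I(\beta)^se(-\beta\cdot y)\,d\beta.$$
A tuple $(Q_1,\ldots,Q_s)$ is called \emph{regular} if the map $(Q_i)\mapsto\sum Q_i^k$ has a
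surjective differential there. We can now state the main theorem.

\begin{theorem}
\label{th:sum}
Let $r$ be admissible for the lattice $\Lambda$ and let $s>(12k+4)r$. Then $\mathfrak S$ and
$\mathfrak I$ converge absolutely, and there is a $\delta>0$ such that
$$\mathcal N(P,X)=\mathfrak S(P)\,\mathfrak I(P/X^k)\,X^{sN-kM}+O(X^{sN-kM-\delta}),$$
uniformly for $P\in\Lambda^k$ and $X\ge1$. Moreover:
\begin{enumerate}
\item $\mathfrak I$ is continuous, and it is positive at $\sum Q_i^k$ for every regular real tuple
with all $\|Q_i\|<1$;
\item there is an integer $q_0\ge1$ such that $\mathfrak S(P)\gg1$ for all $P$ congruent modulo
$q_0\Lambda^k$ to a sum of $s-4kr$ $k$th powers of elements of $\Lambda$.
\end{enumerate}
\end{theorem}

Together with Section \ref{sec:powers}, this gives the first table of the introduction. The proof
is by the circle method.

\medskip

\textbf{Notation.}
Put $t=(6k+2)r$, so that $s\ge2t+1$. For $\alpha\in(\Rr/\Zz)^M$ let
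$$S(\alpha)=\sum_{\|f\|\le X}e(\alpha\cdot f^k),\qquad\text{so that}\qquad
\mathcal N(P,X)=\int S(\alpha)^se(-\alpha\cdot P)\,d\alpha.$$
Write $h(\gamma,\beta)=\max(\ord\gamma,\|\beta\|)$. For $1\le Q\le X$, let $\mathfrak M(Q)$ be the
set of points $\gamma+X^{-k}\beta$ with $h(\gamma,\beta)\le Q$, and let $\mathfrak m(Q)$ be its
complement.

\medskip

\textbf{Minor arcs.}
The integral $\int|S|^{2t}$ counts the solutions of the equation of degree $k$ in (\ref{eq:sys}).
The differences between the two sides of the other equations take $O(X^{K-kM})$ values. By
orthogonality, no value is taken more often than zero. So Theorem \ref{th:mean} gives
\begin{equation}
\label{eq:hua}
\int|S|^{2t}\ll X^{2tN-kM+\eps}.
\end{equation}

Next we show that, with $\sigma=2^{-k}/M$,
\begin{equation}
\label{eq:weyl}
S(\alpha)\ll X^{N+\eps}Q^{-\sigma}\qquad(\alpha\in\mathfrak m(Q)).
\end{equation}
We may assume that $Q$ is large. Fix $g_1,\ldots,g_M\in\Lambda$ whose $k$th powers form a basis of
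$\Lambda^k\otimes\Qq$, and put $Y=Q^{1/2M}$. By Dirichlet's theorem there are reduced fractions
$a_i/q_i$ with $q_i\le X^k/Y$ and $|\alpha\cdot g_i^k-a_i/q_i|\le Y/(q_iX^k)$. If all the $q_i$ were
at most $Y$, solving a fixed linear system would give $\alpha=\gamma+X^{-k}\beta$ with
$h(\gamma,\beta)\ll Y^M=Q^{1/2}$, which is excluded. So $q_i>Y$ for some $i$. The box $\|f\|\le X$ is
a disjoint union of $O(X^{N-1})$ progressions of difference $g_i$ and of length $O(X)$. On each of them the
phase is a polynomial of degree $k$ with leading coefficient $\alpha\cdot g_i^k$. By Weyl's
inequality \cite[Chapter 3]{Da} its sum is
$$\ll X^{1+\eps}(q_i^{-1}+X^{-1}+q_iX^{-k})^{2^{1-k}}\ll X^{1+\eps}Q^{-\sigma}.$$
This proves (\ref{eq:weyl}). With (\ref{eq:hua}) it yields
\begin{equation}
\label{eq:minor}
\int_{\mathfrak m(Q)}|S|^s\ll X^{sN-kM+\eps}Q^{-\sigma}.
\end{equation}

\medskip

\textbf{Major arcs.}
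Suppose that $Q\ge2$ and $X=Q^{2M+5}$. Each point of $\mathfrak M(Q)$ then comes from a single pair
$(\gamma,\beta)$ with $h(\gamma,\beta)\le Q$. Splitting $S$ into classes modulo $\ord\gamma$ and
comparing each sum with an integral, we get
$$S(\gamma+X^{-k}\beta)=X^NS_\gamma I(\beta)+O(Q^2X^{N-1}).$$
There are at most $Q^{M+1}$ elements $\gamma$, and $\beta$ runs over a set of volume $(2Q)^M$. Hence
\begin{multline}
\label{eq:major}
X^{kM-sN}\int_{\mathfrak M(Q)}S(\alpha)^se(-\alpha\cdot P)\,d\alpha\\
=\sum_{\ord\gamma\le Q}S_\gamma^se(-\gamma\cdot P)\int_{\|\beta\|\le Q}I(\beta)^s
e(-\beta\cdot P/X^k)\,d\beta+O(Q^{-2}).
\end{multline}

The same computation, with absolute values, proves the convergence. Take $X=(2Q)^{2M+5}$. The pairs
with $Q<h(\gamma,\beta)\le2Q$ give distinct points of $\mathfrak m(Q)$. So (\ref{eq:minor}), with
$\eps$ small enough, shows that
$$\sum_\gamma\int_{Q<h(\gamma,\beta)\le2Q}|S_\gamma I(\beta)|^s\,d\beta\ll Q^{-\sigma/2}.$$
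This inequality does not involve $X$. Summing over dyadic ranges, the same bound holds for the region
$h(\gamma,\beta)>Q$. As $S_0=1$, and $I$ is continuous with $I(0)\ne0$, both $\sum|S_\gamma|^s$ and
$\int|I|^s$ are finite. Moreover the main term of (\ref{eq:major}) is
$\mathfrak S(P)\mathfrak I(P/X^k)+O(Q^{-\sigma/2})$. The asymptotic formula now follows from
(\ref{eq:minor}) and (\ref{eq:major}) with $Q=X^{1/(2M+5)}$.

\medskip

\textbf{Local densities.}
The function $I^s$ is the Fourier transform of the image of the Lebesgue measure of $[-1,1]^{sN}$
under $(Q_i)\mapsto\sum Q_i^k$. It is integrable, so this image has the continuous density
$\mathfrak I$. Near the image of a regular interior point, this measure dominates a positive multiple
of the Lebesgue measure. This proves (1).

By the Chinese remainder theorem $\mathfrak S(P)=\prod_p\sigma_p(P)$, where $\sigma_p$ is the part of
the series in which $\ord\gamma$ is a power of $p$. By orthogonality
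$$\sigma_p(P)=\lim_{c\to\infty}p^{cM}\,\mathrm{Prob}\big(Q_1^k+\cdots+Q_s^k\equiv P\bmod p^c\big),$$
the $Q_i$ being uniform in $\Lambda\otimes\Zz_p$. Since $\sum|S_\gamma|^s$ converges, there is a $p_0$
such that $\prod_{p>p_0}\sigma_p(P)\ge\frac12$ for all $P$.

Let $p\le p_0$. We use a classical result of Hardy and Littlewood \cite[Chapter 5]{Da}:
\begin{equation}
\label{eq:HL}
\text{every element of $\Zz_p$ is $c_1^k+\cdots+c_{4k}^k$ with $c_j\in\Zz_p$ and $c_1$ a unit.}
\end{equation}
Apply it to $0$, and take $f_1,\ldots,f_r$ as in Corollary \ref{cor:rank}(1). The $4kr$ elements
$c_jf_i$ form a regular tuple over $\Qq_p$, and the sum of their $k$th powers is zero. By the implicit
function theorem there is an $a_p$ such that the distribution of a sum of $4kr$ random $k$th powers
dominates a positive multiple of the Haar measure of $p^{a_p}\Lambda^k\otimes\Zz_p$. Put
$q_0=\prod_{p\le p_0}p^{a_p}$. If $P\equiv\sum_{i\le s-4kr}g_i^k$ modulo $q_0$, restrict the other
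$s-4kr$ variables by $Q_i\equiv g_i\bmod p^{a_p}$. This gives a positive lower bound for $\sigma_p(P)$
which does not depend on $P$. So (2) holds, and Theorem \ref{th:sum} is proved.\hfill\qedsymbol

\medskip

\textbf{Consequences.}
For odd $k$ there is no real condition.

\begin{corollary}
\label{cor:odd}
Let $k$ be odd and $s>(12k+4)r$. There is a constant $C$ such that
$\mathcal N(P,X)\asymp X^{sN-kM}$ for all $X\ge C\|P\|^{1/k}$ and all non-zero $P\in\Lambda^k$
satisfying the congruence condition of Theorem \ref{th:sum}(2). In particular this holds for all non-zero
$P\in q_0\Lambda^k$.
\end{corollary}

\begin{proof}
Take $f_1,\ldots,f_r$ as in Corollary \ref{cor:rank}(1) and $c>0$ small. The tuple
$(cf_1,-cf_1,\ldots,cf_r,-cf_r,0,\ldots,0)$ is regular, so $\mathfrak I$ is bounded below by a positive
constant near $0$. For large $C$ the point $P/X^k$ is close to $0$ and $X$ is large, so that the main
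term dominates.
\end{proof}

For polynomials, a few more terms make the congruence condition explicit.

\begin{corollary}
\label{cor:strict}
Let $k\ge3$ be odd and $n\ge1$. Every polynomial $P\in k!\,\Zz[x_1,\ldots,x_n]$ of degree at least
$(n+1)k^2$ is a sum
$$P=Q_1^k+\cdots+Q_s^k,\qquad Q_i\in\Zz[x_1,\ldots,x_n],$$
with $\deg Q_i^k<\deg P+k$, $\|Q_i\|\le C\|P\|^{1/k}$ and $s\le c_nk^{n+2}$. Here $c_n$ depends only on
$n$, and $C$ only on $n$, $k$ and $\deg P$.
\end{corollary}

\begin{proof}
Let $\Lambda$ be the lattice of polynomials of degree at most $d=\lceil\deg P/k\rceil$. By
Proposition \ref{prop:poly} and Corollary \ref{cor:odd}, it is enough to show that, modulo any
integer $q\ge1$, $P$ is a sum of $O_n(k^{n+2})$ $k$th powers of elements of $\Lambda$, the bound being
independent of $q$ and $d$.

We work with forms in $n+1$ variables. Put $c=\lfloor d/((n+1)(k-1))\rfloor\ge1$. To a monomial $x^w$
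of degree $kd$ attach the exponent $u=c\lfloor w/((k-1)c)\rfloor$. Then $x^{(k-1)u}$ divides $x^w$, and
$$d\le\frac{kd}{k-1}-(n+1)c<\deg x^u\le\frac{kd}{k-1}.$$
Each coordinate of $u$ takes at most $2(n+1)k+1$ values, and $n$ of the coordinates leave at most $n+1$
choices for the last one. So there are $O_n(k^n)$ exponents $u$. For each of them choose a monomial $g$
of degree $d$ dividing $x^u$. We obtain $P=\sum_gk!\,g^{k-1}h_g$ with $h_g\in\Lambda$. The classical
identity
$$k!\,g^{k-1}h=\sum_{i=0}^{k-1}(-1)^{k-1-i}\binom{k-1}i(h+ig)^k-\frac{(k-1)\,k!}{2}\,g^k$$
writes each term as an integer combination of $k+1$ $k$th powers. By (\ref{eq:HL}) and the Chinese
remainder theorem, each integer is a sum of $4k$ $k$th powers modulo~$q$.
\end{proof}

Over $\Qq$ the congruence condition disappears, whatever the parity of $k$.

\begin{corollary}
\label{cor:rational}
Let $s>(12k+4)r$. Suppose that $P\in\Lambda^k\otimes\Qq$ is an interior point of the set of sums of $s-r$
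$k$th powers of elements of $\Lambda\otimes\Rr$. Then $P$ is a sum of $s$ $k$th powers of elements of
$\Lambda\otimes\Qq$.
\end{corollary}

\begin{proof}
With $f_1,\ldots,f_r$ as before and $c>0$ small, $P-\sum(cf_i)^k$ is a sum of $s-r$ real $k$th powers.
So $P$ has a regular real representation with $s$ terms, and $\mathfrak I(P/C^k)>0$ for some $C>0$. Let
$\lambda$ be a large integer such that $\lambda^kP\in q_0\Lambda^k$. Theorem \ref{th:sum} gives
$\mathcal N(\lambda^kP,C\lambda)>0$, and we divide a solution by $\lambda$.
\end{proof}

\medskip

\textbf{Question.}
For fixed $n$, a factor of order $k$ remains between our number of terms and the counting bound. Does
Corollary \ref{cor:strict}, or even formula (\ref{eq:main}), hold with $O_n(k^{n+1})$ terms? For $n=0$ the
existence of such representations is the theorem of Chow and Dietmann \cite{CD}.


\begin{thebibliography}{99}

\bibitem{Bi1} B.J. Birch,
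{\it Waring's problem in algebraic number fields.}
Proc. Cambridge Philos. Soc. 57 (1961), 449--459.

\bibitem{Bi2} B.J. Birch,
{\it Forms in many variables.}
Proc. Roy. Soc. London Ser. A 265 (1962), 245--263.

\bibitem{BC} A. Bodin, M. Car,
{\it Waring's problem for polynomials in two variables.}
Proc. Amer. Math. Soc. 141 (2013), 1577--1589.

\bibitem{BDG} J. Bourgain, C. Demeter, L. Guth,
{\it Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three.}
Ann. of Math. 184 (2016), 633--682.

\bibitem{CH} T. Chinburg, M. Henriksen,
{\it Sums of $k$-th powers in the ring of polynomials with integer coefficients.}
Acta Arith. 29 (1976), 227--250.

\bibitem{CD} S. Chow, R. Dietmann,
{\it A linear bound in Waring's problem.}
Preprint, arXiv:2611.29821.

\bibitem{Da} H. Davenport,
{\it Analytic methods for Diophantine equations and Diophantine inequalities.}
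Second edition, Cambridge University Press (2005).

\bibitem{Fi} S. Finski,
{\it On the metric structure of section ring.}
arXiv:2209.03853.

\bibitem{FOS} R. Fr\"oberg, G. Ottaviani, B. Shapiro,
{\it On the Waring problem for polynomial rings.}
Proc. Natl. Acad. Sci. USA 109 (2012), 5600--5602.

\bibitem{GaVa} L. Gallardo, L. Vaserstein,
{\it The strict Waring problem for polynomial rings.}
J. Number Theory 128 (2008), 2963--2972.

\bibitem{GOZZ} S. Guo, C. Oh, R. Zhang, P. Zorin-Kranich,
{\it Decoupling inequalities for quadratic forms.}
Duke Math. J. 172 (2023), 387--445.

\bibitem{GZ} S. Guo, R. Zhang,
{\it On integer solutions of Parsell--Vinogradov systems.}
Invent. Math. 218 (2019), 1--81.

\bibitem{HL} M. Hase-Liu,
{\it The asymptotic in Waring's problem over function fields beyond twice the degree.}
Preprint, arXiv:2609.11888.

\bibitem{LiWo} Y.-R. Liu, T.D. Wooley,
{\it Waring's problem in function fields.}
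J. Reine Angew. Math. 638 (2010), 1--67.

\bibitem{PPW} S.T. Parsell, S.M. Prendiville, T.D. Wooley,
{\it Near-optimal mean value estimates for multidimensional Weyl sums.}
Geom. Funct. Anal. 23 (2013), 1962--2024.

\bibitem{RM} S.L. Rydin Myerson,
{\it Quadratic forms and systems of forms in many variables.}
Invent. Math. 213 (2018), 205--235.

\bibitem{Sa} W. Sawin,
{\it The asymptotic in Waring's problem over function fields via a singular locus in the circle method.}
arXiv:2412.14053.

\bibitem{Si} C.L. Siegel,
{\it Generalization of Waring's problem to algebraic number fields.}
Amer. J. Math. 66 (1944), 122--136.

\bibitem{Wo1} T.D. Wooley,
{\it Vinogradov's mean value theorem via efficient congruencing.}
Ann. of Math. 175 (2012), 1575--1627.

\bibitem{Wo2} T.D. Wooley,
{\it Nested efficient congruencing and relatives of Vinogradov's mean value theorem.}
Proc. London Math. Soc. 118 (2019), 942--1016.

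\bibitem{Wo3} T.D. Wooley,
{\it Efficient congruencing in $\Zz[t]$ modulo $t^2$.}
Preprint, arXiv:2611.03487.

\bibitem{Ze} S. Zelditch,
{\it Szeg\H{o} kernels and a theorem of Tian.}
Internat. Math. Res. Notices (1998), no. 6, 317--331.

\end{thebibliography}
\end{document}
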